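\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\title[Optimal Robust ICA and the Darmois--Skitovich Theorem]{Minimax Optimal Robust Independent Component Analysis and a Dimension-Free Darmois--Skitovich Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

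\begin{document}

\begin{abstract}
In this paper we determine how accurately independent components can be recovered from high-dimensional, heavy-tailed and contaminated data. We introduce an affine equivariant estimator, based on the ranks of linear projections, which has no tuning parameters. Given $n$ observations in $\R^d$, of which an adversary has replaced an $\eps$ fraction, it recovers each source with error $O((\sqrt{d/n}+\eps)/\gamma)$, where $\gamma$ is the distance of that source from the Gaussian family. This holds as soon as $\sqrt{d/n}+\eps$ is below a fixed power of $\gamma$. The sources need not have moments or densities, and the mixing matrix can be arbitrarily ill-conditioned. A lower bound shows that the rate is optimal simultaneously in $n$, $d$, $\eps$ and $\gamma$. The same construction gives finite sample confidence regions that are valid for all source distributions. These results follow from a quantitative form of the Darmois--Skitovich theorem: if the coordinates of an invertible linear mixture of independent variables are nearly independent, then every non-Gaussian variable is nearly proportional to one of the coordinates, with an error that is linear in the amount of dependence and free of the dimension.
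\end{abstract}

\maketitle

\section{Introduction}

Given $n$ observations of a random vector $X\in\R^d$, the {\it independent component analysis} (ICA) problem is to recover the invertible matrix $\bm A$ in the model
\begin{align}\label{eq:model}
X=\bm A S+b ,
\end{align}
where $b\in\R^d$ and the {\it sources} $S_1,\ldots,S_d$ are mutually independent with unknown laws. The subject rests on the theorem of Darmois \cite{darmois} and Skitovich \cite{skitovich}: if two linear forms in independent variables are independent, then every variable that appears in both is Gaussian. Comon \cite{comon} deduced that $\bm A$ is determined up to the order and scale of its columns when at most one source is Gaussian. No other property of the sources is needed for this (see \cite{klr,forre}).

Guarantees for estimation have required much more. For fixed $d$, there are methods based on characteristic functions \cite{cb05}, estimated scores \cite{cb06}, log-concave likelihood \cite{sy}, ranks \cite{ip,hm}, copulas \cite{kp} and distance covariance \cite{mt}. Some of these are consistent under very weak conditions, but their rates of convergence rely on moment or smoothness assumptions. With robustness in mind, Niu and Bhattacharya \cite{nb} proposed minimizing a rank-based measure of joint dependence, the rank joint distance covariance. They proved consistency in fixed dimension for data with finite variance and a bounded density. Their estimator comes without a rate or a guarantee under contamination, and it begins by whitening with the sample covariance matrix, which a single outlier can move arbitrarily far.

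The problem is harder when $d$ is large. The closest result to ours is that of Auddy and Yuan \cite{ay}, who showed that the minimax rate is $\sqrt{d/n}$ for uncontaminated data whose sources have bounded higher moments and excess kurtosis bounded away from zero. Polynomial-time algorithms are known under conditions on the cumulants \cite{gvx}, and for heavy tails when either a moment of order greater than one exists or the columns of $\bm A$ are orthogonal \cite{agnr}. Under adversarial contamination, Kothari and Steurer \cite{ks} gave a polynomial-time algorithm under moment conditions, and Jia, Kothari and Vempala \cite{jkv} obtained the optimal error $O(\eps)$ for uniformly distributed sources. To the best of our knowledge, the optimal accuracy for general non-Gaussian sources was not known, with or without contamination. One obstacle is that the existing stability results for the Darmois--Skitovich theorem and its two-variable case \cite{gabovich,klr,mk} concern a fixed number of summands with fixed nonzero coefficients. In ICA the number of summands grows, and the coefficients of interest tend to zero.

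In this paper we show that non-Gaussianity alone suffices for estimation at the optimal rate. Our estimator minimizes the largest rank dependence between two linear combinations of disjoint sets of estimated components (Section \ref{sec:estimator}). Write $\gamma$ for the distance of a source from the Gaussian family (Definition \ref{defn:gamma}), which is positive for every non-Gaussian law. We prove the following:

\begin{itemize}

\item {\it Optimal rate without moment assumptions}: If an $\eps$ fraction of the data is replaced arbitrarily, each source is recovered with error at most
\begin{align}\label{eq:rate}
C\cdot\frac{\sqrt{d/n}+\eps}{\gamma},
\end{align}
provided that $\sqrt{d/n}+\eps\leq c\gamma^{15}$, where $c,C$ are universal constants (Theorem \ref{thm:ica}). The source may be discrete or have arbitrarily heavy tails, and the bound does not depend on $\bm A$ or on the laws of the other sources. The rate \eqref{eq:rate} cannot be improved in any of its four parameters (Theorem \ref{thm:minimax}).

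\item {\it Robustness in high dimensions}: For given $\gamma$, the sample size needed is linear in $d$, and the fraction of outliers tolerated is a constant that does not depend on $d$. The estimator does not use $\eps$ or $\gamma$.

\item {\it Distribution-free confidence regions}: A sublevel set of the objective function, with a threshold that does not depend on the source distributions, contains $\bm A^{-1}$ with prescribed probability in finite samples. Every matrix in this set attains the rate \eqref{eq:rate} (Theorem \ref{thm:ica}).

\item {\it A dimension-free Darmois--Skitovich theorem}: If the coordinates of an invertible linear mixture of the sources have dependence $\delta\le c\gamma^{15}$, then a source at distance $\gamma$ from the Gaussian family is within $C\delta/\gamma$ of a multiple of one coordinate (Theorem \ref{thm:stability}).

\end{itemize}

The last result is the core of the paper. The passage from it to \eqref{eq:rate} follows the minimum distance principle of robust statistics \cite{dl,cgr,zjs}. Our results concern statistical accuracy: we do not give an algorithm that is polynomial in $d$, and we do not claim that the exponent $15$ is optimal (see Remark \ref{remark:limits}).

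\section{Measures of Dependence and Non-Gaussianity}

In this section we define the quantities that appear in the main theorems. The dependence measure is introduced in Section \ref{sec:dep} and the measure of non-Gaussianity in Section \ref{sec:gamma}.

\subsection{Notations}

Throughout, $c$ and $C$ denote positive universal constants whose values may change between occurrences. We write $x\lesssim y$ for $x\leq Cy$, and $x\asymp y$ when $x\lesssim y\lesssim x$. The standard basis of $\R^d$ is $e_1,\ldots,e_d$, the $j$-th row of a matrix $\bm M$ is $\bm M_j$, and $\angle(u,v)\in[0,\pi/2]$ is the angle between the lines spanned by $u$ and $v$. Point masses count as Gaussian laws. For $x\in\R$ and a random variable $Y$, let
\begin{align*}
m(x):=\min\{|x|,1\}\qquad\text{and}\qquad \rho(Y):=\min_{z\in\R}\E\, m(Y-z).
\end{align*}
Thus $\rho(Y)$ is a truncated mean deviation. It is defined for every $Y$ and vanishes only when $Y$ is constant.

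\subsection{A Rank-Based Measure of Joint Dependence}\label{sec:dep}

For real random variables $U$ and $V$, let
\begin{align*}
\dep(U,V):=\sup_{s,t\in\R}\big|\P(U\leq s,V\leq t)-\P(U\leq s)\P(V\leq t)\big| .
\end{align*}
Its empirical version is the Kolmogorov-type statistic of Blum, Kiefer and Rosenblatt \cite{bkr}, which depends only on the ranks of the two samples.

\begin{definition}\label{defn:Delta}
The {\it projection dependence} of a random vector $Y\in\R^d$ is
\begin{align*}
\Delta(Y):=\sup\big\{\dep(\langle u,Y\rangle,\langle v,Y\rangle):\ u,v\in\R^d\text{ have disjoint supports}\big\}.
\end{align*}
\end{definition}

By the Cram\'er--Wold device, $\Delta(Y)=0$ if and only if the coordinates of $Y$ are mutually independent. It does not change when the coordinates are permuted, shifted or rescaled.

\begin{remark}
Distances between pairwise copulas and the independence copula were used for ICA by Kirshner and P\'oczos \cite{kp}, and dependence between blocks of coordinates by Matteson and Tsay \cite{mt}. Pairs of coordinates do not suffice in high dimensions. For example, if the sources are i.i.d.\ random signs and $\bm M$ is a normalized Hadamard matrix, then any two coordinates of $\bm MS$ have dependence $O(d^{-1/2})$ by the Berry--Esseen theorem, although no coordinate resembles a source.
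\end{remark}

\subsection{Distance from the Gaussian Family}\label{sec:gamma}

The location and scale of a source can be absorbed into $b$ and $\bm A$. We fix them using quantiles.

\begin{definition}\label{defn:gamma}
A real random variable $S$ is {\it standardized} if $0$ is a median of $S$ and $\P(|S|\leq1)\geq 9/10$. Its {\it non-Gaussianity} is
\begin{align*}
\gamma(S):=\inf_{\mu\in\R,\,\sigma\geq0}\ \sup_{h\in\mathcal H}\big|\E h(S)-\E h(\mu+\sigma N)\big| ,
\end{align*}
where $N\sim N(0,1)$, and $\mathcal H$ is the set of $h\in C^3(\R)$ with $\max_{0\leq k\leq 3}\|h^{(k)}\|_\infty\leq1$ and $\|h''\|_{L^1}\leq1$.
\end{definition}

Every random variable can be standardized by an affine change. If no atom has mass $9/10$ or more, this can be done so that also $\P(|S|\geq1)\geq1/10$. The following properties are proved in Appendix \ref{sec:prelim}.

\begin{proposition}\label{ppn:gamma}
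Let $S$ be standardized, and let $\ell$ be the L\'evy distance of its law from the set of Gaussian laws. Then the following hold:
\begin{itemize}
\item[$(1)$] $\ell^4\lesssim\gamma(S)\leq 2\rho(S)\leq2$. In particular, $\gamma(S)>0$ whenever $S$ is not Gaussian.
\item[$(2)$] If $\P(|S|\geq1)\geq1/10$, then $\rho(S)\geq1/40$.
\end{itemize}
\end{proposition}

\section{Dimension-Free Stability of the Darmois--Skitovich Theorem}

In this section we show that nearly independent linear forms must nearly separate the sources. We begin with two variables, to which the general case will be reduced.

\subsection{Splitting a Single Source}

Let $S$ be a standardized random variable, let $G$ be any random variable independent of $S$, and let $\theta\in\R$. Consider the decomposition $S=U+V$, where
\begin{align}\label{eq:UV}
U=\theta S+G\qquad\text{and}\qquad V=(1-\theta)S-G .
\end{align}
When $S$ is Gaussian and $0<\theta<1$, a suitable Gaussian $G$ makes $U$ and $V$ independent. Otherwise, they can be nearly independent only if one of them is nearly constant.

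\begin{theorem}\label{thm:two}
There are universal constants $c,C>0$ with the following property. If $\gamma:=\gamma(S)>0$ and $\dep(U,V)\leq c\gamma^{15}$, then
\begin{align*}
\min\{\rho(U),\rho(V)\}\leq C\,\frac{\dep(U,V)}{\gamma}.
\end{align*}
\end{theorem}

The proof of Theorem \ref{thm:two} is given in Appendix \ref{sec:twopf}. The uniformity in $\theta$ and in the law of $G$ is essential, because $G$ will be an unknown combination of all the remaining sources.

\subsection{Mixtures in Arbitrary Dimension}

We make only the following assumption on the sources.

\begin{assumption}\label{assumption:S}
The coordinates of $S=(S_1,\ldots,S_d)$ are mutually independent and standardized. We write $\gamma_i:=\gamma(S_i)$ and $\tau:=\min_k\rho(S_k)$.
\end{assumption}

\begin{theorem}\label{thm:stability}
There are universal constants $c,C>0$ with the following property. Suppose Assumption \ref{assumption:S} holds, $\bm M$ is invertible, and $Y=\bm MS$ satisfies $\Delta(Y)\leq\delta$ for some $\delta>0$. Let $\mathcal I:=\{i:\delta\leq c\gamma_i^{15}\}$. Then there are an injective map $\pi:\mathcal I\to\{1,\ldots,d\}$ and nonzero scalars $\lambda_i$ such that, for every $i\in\mathcal I$, the following hold:
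\begin{itemize}
\item[$(1)$] $($Sources$)$ $\rho(\lambda_iY_{\pi(i)}-S_i)\leq C\delta/\gamma_i$.
\item[$(2)$] $($Rows$)$ $\sin\angle(\bm M_{\pi(i)},e_i)\leq C\delta/(\gamma_i\tau)$.
\item[$(3)$] $($Columns$)$ If $\E S_k^2\leq v^2$ for all $k$, where $v\geq1$, then $\sin\angle(\bm M^{-1}e_{\pi(i)},e_i)\leq Cv\delta/(\gamma_i\tau^2)$.
\end{itemize}
\end{theorem}

The proof is given in Appendix \ref{sec:stabilitypf}. Part (1) bounds the combined interference from all the other sources, any number of which may be Gaussian. By Proposition \ref{ppn:gamma}, $\tau\geq1/40$ when $\P(|S_k|\geq1)\geq1/10$ for all $k$, and in general $\tau\geq\min_k\gamma_k/2$. Letting $\delta\downarrow0$ recovers the classical identifiability of non-Gaussian sources.

\subsection{Proof Outline}

The classical proof of the Darmois--Skitovich theorem takes one finite difference of a log-characteristic function for each summand, which does not lead to dimension-free bounds. We proceed instead in three steps:

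\begin{itemize}

\item Write $S_i=\sum_j(\bm M^{-1})_{ij}Y_j$ and split this sum into two parts. The parts are nearly independent and add up to exactly $S_i$, so they have the form \eqref{eq:UV}. Theorem \ref{thm:two} says that one of them is small. Moving the splitting point from left to right then finds a single term that carries $S_i$.

\item For small $\theta>0$, the variables $S$ and $G$ contribute to the dependence of $U$ and $V$ with opposite signs. Near cancellation forces $G$ to be of size $O(\sqrt\theta)$ and controls the tails of both variables. To first order, the cancellation is Stein's identity \cite{stein} for $S$, with error $O(\dep(U,V)/\sqrt\theta)$. This gives the linear bound.

\item For larger $\theta$, we recombine independent copies to construct a nearly independent decomposition with parameter $\theta^k$ in place of $\theta$. For suitable $k$ this contradicts the previous step.

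\end{itemize}

\section{Robust Independent Component Analysis}

In this section we apply Theorem \ref{thm:stability} to estimation in the following contamination model.

\begin{assumption}\label{assumption:data}
A sample of size $n$ is drawn i.i.d.\ from \eqref{eq:model}, where $d\geq 2$ and $S$ satisfies Assumption \ref{assumption:S}. An adversary, who knows the model and sees the sample, then replaces at most $\eps n$ of the points by arbitrary ones. We observe the resulting points $X_1,\ldots,X_n$.
\end{assumption}

\subsection{The Rank-Based Estimator}\label{sec:estimator}

For an invertible matrix $\bm W$, let $\Delta_n(\bm W)$ be the projection dependence of the empirical distribution of $\bm WX_1,\ldots,\bm WX_n$. Define
\begin{align}\label{eq:estimator}
\hat{\bm W}\in\operatorname*{arg\,min}_{\bm W\text{ invertible}}\Delta_n(\bm W).
\end{align}
The minimum is attained because $\Delta_n$ takes finitely many values, and our results hold for every minimizer. The set of minimizers is equivariant under invertible affine maps of the data, so no whitening is needed. For $\alpha\in(0,1)$ and a sufficiently large universal constant $C_0$, set
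\begin{align*}
t_n:=C_0\sqrt{\frac{d+\log(1/\alpha)}{n}}+3\eps\qquad\text{and}\qquad\mathcal C_n:=\{\bm W\text{ invertible}:\Delta_n(\bm W)\leq t_n\}.
\end{align*}

\begin{theorem}\label{thm:ica}
Suppose Assumption \ref{assumption:data} holds. Then with probability at least $1-\alpha$, both $\bm A^{-1}$ and $\hat{\bm W}$ belong to $\mathcal C_n$, and for every $\bm W\in\mathcal C_n$ the conclusions of Theorem \ref{thm:stability} hold with $\bm M=\bm W\bm A$ and $\delta=2t_n$. In particular, every source with $t_n\leq c\gamma_i^{15}$ is matched to its own row $\pi(i)$ of $\bm W$, and for some scalar $\lambda_i$,
\begin{align*}
\rho\big(\lambda_i\langle \bm W_{\pi(i)},X\rangle-S_i\big)\lesssim\frac{t_n}{\gamma_i}\qquad\text{and}\qquad\sin\angle\big((\bm W\bm A)_{\pi(i)},e_i\big)\lesssim\frac{t_n}{\gamma_i\tau}.
\end{align*}
Here $\rho$ is computed for fixed $\bm W$ and a new observation $X=\bm AS+b$.
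\end{theorem}

The proof of Theorem \ref{thm:ica} is given in Appendix \ref{sec:icapf}. The coverage of $\mathcal C_n$ needs an upper bound on $\eps$, but it does not need the sources to be non-Gaussian. The proof also allows for misspecification: if the sampling law is within total variation distance $\eps'$ of an ICA model, the theorem holds with $\eps+\eps'$ in place of $\eps$.

\begin{remark}
Consider sources with mean zero, unit variance, a bounded moment of some order greater than four, and excess kurtosis bounded away from zero. These laws form a weakly compact set containing no Gaussian law. After subtracting the median and dividing by $5$ they are standardized, with $\gamma_i$ and $\tau$ bounded below. For well-conditioned $\bm A$, part (3) of Theorem \ref{thm:stability} then shows that the columns of $\hat{\bm W}^{-1}$ estimate the directions of the columns of $\bm A$ at rate $\sqrt{d/n}+\eps$. For $\eps=0$ this is the rate of Auddy and Yuan \cite{ay}. Part (3) gives the same rate with only second moments and no condition on the kurtosis.
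\end{remark}

\subsection{Minimax Optimality}

Let $\mathcal P_{d,\gamma}$ be the set of models \eqref{eq:model} that satisfy Assumption \ref{assumption:S} with $\min_i\gamma_i\geq\gamma$ and $\tau\geq1/40$. We measure the error by
\begin{align*}
L(\bm W,\bm A):=\min_{\pi}\max_{1\leq i\leq d}\sin\angle\big((\bm W\bm A)_{\pi(i)},e_i\big),
\end{align*}
where the minimum is over permutations. This loss ignores the order and scale of the components.

\begin{theorem}\label{thm:minimax}
There are universal constants $c,C,\gamma_0>0$ such that the following hold for all $d\geq2$, $n\geq1$, $\eps\in[0,1]$ and $0<\gamma\leq\gamma_0$, where $r:=\sqrt{d/n}+\eps$:
\begin{itemize}
\item[$(1)$] If $r\leq c\gamma^{15}$, then for every model in $\mathcal P_{d,\gamma}$ and every adversary,
$$\P\big(L(\hat{\bm W},\bm A)\leq Cr/\gamma\big)\geq1-e^{-2d}.$$
\item[$(2)$] For every estimator $\tilde{\bm W}$ there are a model in $\mathcal P_{d,\gamma}$ and an adversary such that
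$$\P\big(L(\tilde{\bm W},\bm A)\geq c\min\{1,r/\gamma\}\big)\geq1/8 .$$
\end{itemize}
\end{theorem}

Part (1) is Theorem \ref{thm:ica} with $\alpha=e^{-2d}$, and part (2) is proved in Appendix \ref{sec:lowerpf}. The lower bound uses a known smooth source density with Gaussian tails, and matrices $\bm A$ that are multiples of orthogonal matrices. Hence unknown source laws, heavy tails and ill-conditioning together increase the minimax error by at most a constant factor in the range of part (1).

\begin{remark}\label{remark:limits}
Two questions remain. The first is the smallest exponent that can replace $15$; Theorem \ref{thm:minimax} leaves the range $c\gamma^{15}<r<\gamma$ undecided. The second is computation. Problem \eqref{eq:estimator} is semialgebraic, so for fixed $d$ it can be solved in time polynomial in $n$ by quantifier elimination \cite{renegar}, but this is not practical. The low-degree lower bound in \cite{ay} suggests that no algorithm polynomial in $d$ succeeds when $n$ is of order $d$. We do not know whether the error $O(\eps/\gamma)$ can be approached in polynomial time, for general sources, with a larger sample.
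\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{agnr} J. Anderson, N. Goyal, A. Nandi, and L. Rademacher. Heavy-tailed independent component analysis. In {\it Proc. FOCS}, 2015.

\bibitem{ay} A. Auddy and M. Yuan. Large-dimensional independent component analysis: Statistical optimality and computational tractability. {\it Ann. Statist.}, 53, 2025.

\bibitem{barbour} A. D. Barbour. Stein's method for diffusion approximations. {\it Probab. Theory Related Fields}, 84, 1990.

\bibitem{bkr} J. R. Blum, J. Kiefer, and M. Rosenblatt. Distribution free tests of independence based on the sample distribution function. {\it Ann. Math. Statist.}, 32, 1961.

\bibitem{cb05} A. Chen and P. J. Bickel. Consistent independent component analysis and prewhitening. {\it IEEE Trans. Signal Process.}, 53, 2005.

\bibitem{cb06} A. Chen and P. J. Bickel. Efficient independent component analysis. {\it Ann. Statist.}, 34, 2006.

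\bibitem{cgr} M. Chen, C. Gao, and Z. Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. {\it Ann. Statist.}, 46, 2018.

\bibitem{comon} P. Comon. Independent component analysis, a new concept? {\it Signal Process.}, 36, 1994.

\bibitem{darmois} G. Darmois. Analyse g\'en\'erale des liaisons stochastiques. {\it Rev. Inst. Internat. Statist.}, 21, 1953.

\bibitem{dl} D. L. Donoho and R. C. Liu. The ``automatic'' robustness of minimum distance functionals. {\it Ann. Statist.}, 16, 1988.

\bibitem{forre} P. Forr\'e. Foundations of independent component analysis. arXiv:2608.13229, 2026.

\bibitem{gabovich} Yu. R. Gabovich. Stability of the characterization of the multivariate normal distribution in the Skitovich--Darmois theorem. {\it J. Soviet Math.}, 16, 1981.

\bibitem{gvx} N. Goyal, S. Vempala, and Y. Xiao. Fourier PCA and robust tensor decomposition. In {\it Proc. STOC}, 2014.

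\bibitem{hm} M. Hallin and C. Mehta. R-estimation for asymmetric independent component analysis. {\it J. Amer. Statist. Assoc.}, 110, 2015.

\bibitem{ip} P. Ilmonen and D. Paindaveine. Semiparametrically efficient inference based on signed ranks in symmetric independent component models. {\it Ann. Statist.}, 39, 2011.

\bibitem{jkv} H. Jia, P. K. Kothari, and S. S. Vempala. Beyond moments: Robustly learning affine transformations with asymptotically optimal error. In {\it Proc. FOCS}, 2023.

\bibitem{klr} A. M. Kagan, Yu. V. Linnik, and C. R. Rao. {\it Characterization Problems in Mathematical Statistics}. Wiley, 1973.

\bibitem{kp} S. Kirshner and B. P\'oczos. ICA and ISA using Schweizer--Wolff measure of dependence. In {\it Proc. ICML}, 2008.

\bibitem{ks} P. K. Kothari and D. Steurer. Outlier-robust moment-estimation via sum-of-squares. arXiv:1711.11581, 2017.

\bibitem{mk} M. M. Mahvari and G. Kramer. Stability of Bernstein's theorem and soft doubling for vector Gaussian channels. {\it IEEE Trans. Inform. Theory}, 69, 2023.

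\bibitem{mt} D. S. Matteson and R. S. Tsay. Independent component analysis via distance covariance. {\it J. Amer. Statist. Assoc.}, 112, 2017.

\bibitem{nb} Z. Niu and B. B. Bhattacharya. Distribution-free joint independence testing and robust independent component analysis using optimal transport. arXiv:2211.15639, 2022.

\bibitem{renegar} J. Renegar. On the computational complexity and geometry of the first-order theory of the reals, I--III. {\it J. Symbolic Comput.}, 13, 1992.

\bibitem{sy} R. J. Samworth and M. Yuan. Independent component analysis via nonparametric maximum likelihood estimation. {\it Ann. Statist.}, 40, 2012.

\bibitem{skitovich} V. P. Skitovich. On a property of the normal distribution. {\it Dokl. Akad. Nauk SSSR}, 89, 1953.

\bibitem{stein} C. Stein. A bound for the error in the normal approximation to the distribution of a sum of dependent random variables. In {\it Proc. Sixth Berkeley Symp.}, vol.~2, 1972.

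\bibitem{tsybakov} A. B. Tsybakov. {\it Introduction to Nonparametric Estimation}. Springer, 2009.

\bibitem{vershynin} R. Vershynin. {\it High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{zjs} B. Zhu, J. Jiao, and J. Steinhardt. Generalized resilience and robust statistics. {\it Ann. Statist.}, 50, 2022.

\end{thebibliography}

\appendix

\section{Preliminary Lemmas and Proof of Proposition \ref{ppn:gamma}}\label{sec:prelim}

We begin by converting a bound on $\dep(U,V)$ into bounds on covariances.

\begin{lemma}\label{lm:cov}
Suppose $\dep(U,V)\leq\delta$. Then $|\Cov[f(U),g(V)]|$ is at most
\begin{itemize}
\item[$(1)$] $\delta$, if $f$ and $g$ are monotone with values in $[0,1]$;
\item[$(2)$] $4\delta$, if $f$ and $g$ are indicators of intervals or of complements of intervals;
\item[$(3)$] $\delta\|f'\|_{L^1}\|g'\|_{L^1}$, if $f$ and $g$ are $C^1$ with integrable derivatives.
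\end{itemize}
\end{lemma}

\begin{proof}
By taking limits and complements, the bound $\delta$ holds for the indicators of any two half-lines. Up to an additive constant, $f$ is a signed mixture of such indicators with total weight at most $1$, $2$ and $\|f'\|_{L^1}$ in the three cases. The same is true of $g$.
\end{proof}

Call a set of the form $\{z\in\R^k:\langle a,z\rangle\leq s,\ \langle a',z\rangle\leq t\}$ a {\it wedge}. This includes half-spaces and strips. For random vectors $Z,Z'$ in $\R^k$, let
$$D(Z,Z'):=\sup_{E\text{ a wedge}}|\P(Z\in E)-\P(Z'\in E)|.$$
This satisfies the triangle inequality. If $\xi$ is a random vector independent of $Z$ and of $Z'$, and $\Lambda$ is a linear map, then conditioning on $\xi$ gives
\begin{align}\label{eq:contraction}
D\big(\Lambda(Z,\xi),\Lambda(Z',\xi)\big)\leq D(Z,Z').
\end{align}

\begin{lemma}\label{lm:wedge}
Suppose $\dep(U,V)\leq\delta$, where $0<\delta\leq1$. Let $U^*$ and $V^*$ be independent, with the laws of $U$ and $V$. Then $D((U,V),(U^*,V^*))\leq12\sqrt\delta$.
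\end{lemma}

\begin{proof}
Let $F_U$ be the distribution function of $U$, and put $\xi=F_U(U-)+\omega(F_U(U)-F_U(U-))$, where $\omega$ is an independent uniform variable on $(0,1)$. Define $\zeta$ from $V$ in the same way, using another independent uniform variable. Then $\xi$ and $\zeta$ are uniform, and $(U,V)=(F_U^{-1}(\xi),F_V^{-1}(\zeta))$ almost surely. The conditional probabilities $\P(\xi\leq s\mid U)$ and $\P(\zeta\leq t\mid V)$ are monotone, so $|\P(\xi\leq s,\zeta\leq t)-st|\leq\delta$ by Lemma \ref{lm:cov} (1). Hence the probability that $(\xi,\zeta)$ lies in a given axis-parallel rectangle is within $4\delta$ of its area.

Under $(F_U^{-1},F_V^{-1})$, the preimage of a wedge is $E_1\cap E_2$, where the indicator of each $E_j$ is monotone in each coordinate. Its area is the probability of the wedge under $(U^*,V^*)$. Divide the unit square into $K^2$ equal open cells, ignoring their boundaries, which have probability zero. After reflecting coordinates, $E_j$ is an increasing set. If it meets a cell, it then contains all later cells on the same diagonal. So at most $2K-1$ cells meet both $E_j$ and its complement.

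The cells contained in both $E_1$ and $E_2$ are consecutive in each column, and so are the cells that meet both. Therefore $E_1\cap E_2$ lies between two unions of at most $K$ rectangles, whose areas differ by at most $4/K$. Its probability is thus within $4K\delta+4/K$ of its area. Taking $K=\lceil\delta^{-1/2}\rceil$ completes the proof.
\end{proof}

\begin{lemma}\label{lm:rho}
The following hold:
\begin{itemize}
\item[$(1)$] $\rho(Y+Y')\leq\rho(Y)+\rho(Y')$, and $\rho(tY)\leq\rho(Y)$ for $|t|\leq1$. If $Y$ and $Y'$ are independent, then $\rho(Y+Y')\geq\rho(Y)$.
\item[$(2)$] Under Assumption \ref{assumption:S}, $\rho(\langle a,S\rangle)\gtrsim\tau\, m(\|a\|)$ for every $a\in\R^d$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) follows from the subadditivity and monotonicity of $m$, and from conditioning on $Y'$. For (2), let $\tilde S=S-S'$, where $S'$ is an independent copy of $S$. Then $\rho(\langle a,S\rangle)\geq\frac12\E\, m(\langle a,\tilde S\rangle)$ and $\E\, m(\tilde S_k)\geq\tau$. Given $(|\tilde S_k|)_k$, the variable $\langle a,\tilde S\rangle$ is a Rademacher sum with variance $Q^2=\sum_ka_k^2\tilde S_k^2$. By the Paley--Zygmund inequality its absolute value is at least $Q/2$ with probability at least $3/16$. Hence $\rho(\langle a,S\rangle)\gtrsim\E\, m(Q)$. Let $Q_0=(\sum_ka_k^2m(\tilde S_k)^2)^{1/2}$. Since $Q_0\leq\min\{Q,\|a\|\}$, we have $m(Q)\geq Q_0/\max\{1,\|a\|\}$. Finally,  $\E Q_0\geq\tau\|a\|$ by Jensen's inequality.
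\end{proof}

\begin{proof}[Proof of Proposition \ref{ppn:gamma}]
For $h\in\mathcal H$ we have $|h(S)-h(z)|\leq2m(S-z)$, so comparison with point masses gives $\gamma(S)\leq2\rho(S)$. For $x\in\R$ and $0<w\leq1$ there is a function $h$ with $\bm 1_{(-\infty,x]}\leq h\leq\bm 1_{(-\infty,x+w]}$ and $cw^3h\in\mathcal H$. Hence $\ell\leq w+C\gamma(S)/w^3$, and optimizing over $w$ gives $\ell^4\lesssim\gamma(S)$. The Gaussian laws form a weakly closed set, so $\ell>0$ for non-Gaussian $S$.

For (2), we may assume by symmetry that $\P(S\geq1)\geq1/20$. Then $\E\, m(S-z)\geq1/40$ for $z\leq1/2$. For $z\geq1/2$ it is at least $1/4$, because $\P(S\leq0)\geq1/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:two}}\label{sec:twopf}

This section is organized as follows: Section \ref{sec:compare} compares the contributions of $S$ and $G$ to the dependence. Section \ref{sec:size} bounds the size of $U$. Section \ref{sec:stein} derives Stein's identity, and Section \ref{sec:amplify} reduces the general case to that of small $\theta$.

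Exchanging $U$ and $V$ replaces $(\theta,G)$ by $(1-\theta,-G)$, and shifting $G$ only shifts $U$ and $V$. So we may assume that $\theta\leq1/2$ and that $0$ is a median of $G$. Put
$$\kappa:=1-\theta\geq\tfrac12,\qquad \gamma:=\gamma(S),\qquad \rho_G:=\E\, m(G),$$
and let $\nu$ be a median of $|G|$. Unless stated otherwise, $\delta>0$ denotes any number with $\dep(U,V)\leq\delta\leq10^{-5}$. We will repeatedly use the bounds
\begin{align}\label{eq:tanh}
|\tanh(y+x)-\tanh y|\leq2m(x)\ \text{ for all }y,\qquad|\tanh(y+x)-\tanh y|\gtrsim m(x)\ \text{ for }|y|\leq4 .
\end{align}

\subsection{The Two Contributions to the Dependence}\label{sec:compare}

We first locate the bulk of $G$.

\begin{lemma}\label{lm:bulk}
We have $\P(|G|\leq2)\geq0.85$. Consequently, $\nu\leq2$ and $\nu\leq4\,\E[m(G);|G|\geq\nu]\leq4\rho_G$.
\end{lemma}

\begin{proof}
Since $U+V=S$, Lemma \ref{lm:wedge} gives $\P(|U^*+V^*|\leq1)\geq0.9-12\sqrt\delta\geq0.85$. The variable $U^*+V^*$ has the law of $G$ plus an independent variable. Hence some closed interval of length $2$ contains $G$ with probability at least $0.85$. This interval contains the median $0$, so it lies in $[-2,2]$. The last claim holds because $\P(|G|\geq\nu)\geq1/2$ and $m(\nu)\geq\nu/2$.
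\end{proof}

For bounded functions $f$ and $g$, conditioning on $G$ gives
\begin{align}\label{eq:split}
\Cov[f(U),g(V)]=T_1+T_2,\qquad T_1:=\E\,\Cov[f(U),g(V)\mid G],\qquad T_2:=\Cov[F(G),\Gamma(G)],
\end{align}
where $F(z):=\E f(\theta S+z)$ and $\Gamma(z):=\E g(\kappa S-z)$. For $\lambda>0$ and $R\geq1$, define
\begin{align*}
A(\lambda,R):=\E\Big[m\Big(\frac{\theta S}{\lambda}\Big)m\Big(\frac SR\Big)\Big]\qquad\text{and}\qquad B(\lambda,R):=\E\Big[m\Big(\frac G\lambda\Big)m\Big(\frac G{\kappa R}\Big)\Big].
\end{align*}

\begin{lemma}\label{lm:compare}
Suppose $\lambda>0$, $\lambda\geq\max\{|\theta|,\nu\}$ and $R\geq1$. Write $A=A(\lambda,R)$ and $B=B(\lambda,R)$. If $\theta\leq0$, then $A+B\lesssim\delta$. If $\theta>0$, then $A\lesssim B+\delta$ and $B\lesssim A+\delta$.
\end{lemma}

\begin{proof}
Take $f(u)=\tanh(u/\lambda)$ and $g(v)=\tanh(v/(\kappa R))$ in \eqref{eq:split}. By Lemma \ref{lm:cov} (3), $|T_1+T_2|\leq4\delta$. With independent copies $S'$ and $G'$,
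\begin{align*}
T_1&=\tfrac12\E\big[\big(f(\theta S+G)-f(\theta S'+G)\big)\big(g(\kappa S-G)-g(\kappa S'-G)\big)\big],\\
T_2&=\tfrac12\E\big[\big(F(G)-F(G')\big)\big(\Gamma(G)-\Gamma(G')\big)\big].
\end{align*}
The first integrand has the sign of $\theta$ everywhere, and the second is nonpositive everywhere. It therefore suffices to show that $|T_1|\asymp A$ and $|T_2|\asymp B$.

The upper bounds follow from \eqref{eq:tanh}, together with $|S-S'|\leq2\max\{|S|,|S'|\}$ and the same inequality for $G$.

For the lower bound on $|T_1|$, restrict to the event that $|G|\leq\nu$ and $0$ lies between $S$ and $S'$. Given $S$, this event has probability at least $1/4$. On it, replacing $S'$ by $0$ can only decrease the absolute values of the two differences. Since $|G|/\lambda\leq1$ and $|G|/(\kappa R)\leq4$, the integrand is then $\gtrsim m(\theta S/\lambda)m(S/R)$ in absolute value, by \eqref{eq:tanh}.

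For $|T_2|$, restrict to the event that $0$ lies between $G$ and $G'$, and replace $G'$ by $0$. On $\{|S|\leq1\}$ we have $|\theta S/\lambda|\leq1$ and $|S/R|\leq1$. So \eqref{eq:tanh} and monotonicity give $|F(z)-F(0)|\gtrsim m(z/\lambda)$ and $|\Gamma(z)-\Gamma(0)|\gtrsim m(z/(\kappa R))$. Hence $|T_2|\gtrsim B$.
\end{proof}

\subsection{The Size of $U$}\label{sec:size}

When $\theta\leq0$ there is no cancellation, and the theorem follows quickly.

\begin{lemma}\label{lm:negative}
If $\theta\leq0$ and $\delta\leq c\gamma^2$, then $\rho(U)\lesssim\delta$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lm:compare} with $\lambda=\max\{|\theta|,\nu,\delta\}$ and $R=1$. If $\lambda=|\theta|$, then $A=\E\, m(S)^2\geq\gamma^2/4$ by Proposition \ref{ppn:gamma}, which contradicts $A\lesssim\delta$ when $c$ is small. Hence $|\theta|<\lambda=\max\{\nu,\delta\}\leq2$, and $\kappa\leq3$. It follows that $\E[m(G);|G|\geq\lambda]\leq3B\lesssim\delta$. If $\lambda=\nu$, Lemma \ref{lm:bulk} now gives $\lambda\lesssim\delta$, and otherwise $\lambda=\delta$. Therefore
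$$\rho_G\leq\lambda+\E[m(G);|G|\geq\lambda]\lesssim\delta\qquad\text{and}\qquad\E\, m(\theta S)\leq|\theta|+2A\lesssim\delta.$$
The lemma follows, because $\rho(U)\leq\E\, m(\theta S)+\rho_G$.
\end{proof}

From now on $0<\theta\leq1/2$, and we write $\eta:=\sqrt\theta$. The next lemma controls the tails of $S$ and $G$, on which we have made no assumption.

\begin{lemma}\label{lm:size}
For all $\lambda\geq\max\{\theta,\nu\}$ and $R\geq1$,
\begin{align}\label{eq:tails}
\E\, m(\theta S/\lambda)+\E[m(G);|G|\geq\lambda]\lesssim\frac{\theta R}{\lambda}+\frac{\rho_G}{R}+\delta .
\end{align}
Moreover, $\rho_G\lesssim\eta+\delta$ and $\rho(U)\lesssim\eta+\delta$.
\end{lemma}

\begin{proof}
Let $q(s):=\P(|G|>s)$, and fix $s\geq1$. By restricting to $\{|S|\leq1\}$ and using Lemma \ref{lm:bulk},
$$\P(|U|>2s+3)\geq0.9\,q(2s+4)\qquad\text{and}\qquad\P(|V|\leq3)\geq0.9\cdot0.85 .$$
If both $|U|>2s+3$ and $|V|\leq3$, then $|S|=|U+V|>1$ and $|G|=|\kappa U-\theta V|>s$. This has probability at most $0.1\,q(s)$. Lemma \ref{lm:cov} (2) therefore gives
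$$q(2s+4)\leq\tfrac14q(s)+6\delta .$$
Iterating from $s=1$ and using $q(1)\leq\rho_G$, we obtain $q(s)\lesssim\rho_Gs^{-2}+\delta$ for all $s\geq1$. Since $\int_0^1q(s)\,\dd s=\rho_G$, this implies
$$B(\lambda,R)\leq2\,\E\, m(G/R)=\frac2R\int_0^Rq(s)\,\dd s\lesssim\frac{\rho_G}R+\delta.$$
Now Lemma \ref{lm:compare} gives
\begin{align*}
\E\, m(\theta S/\lambda)&\leq\frac{\theta R}\lambda+A(\lambda,R)\lesssim\frac{\theta R}\lambda+B(\lambda,R)+\delta,\\
\E[m(G);|G|\geq\lambda]&\leq B(\lambda,1)\lesssim A(\lambda,1)+\delta\leq\E\, m(\theta S/\lambda)+\delta .
\end{align*}
This proves \eqref{eq:tails}.

Next, take $\lambda=\max\{\eta,\nu\}\leq2$, so that $\theta/\lambda\leq\eta$. By Lemma \ref{lm:bulk}, $\lambda\leq\eta+4\,\E[m(G);|G|\geq\lambda]$. Hence
$$\rho_G\leq\lambda+\E[m(G);|G|\geq\lambda]\leq\eta+C\Big(\eta R+\frac{\rho_G}R+\delta\Big).$$
Choosing $R$ to be a large constant gives $\rho_G\lesssim\eta+\delta$. Then \eqref{eq:tails} with $R=1$ gives $\E\, m(\theta S)\leq2\,\E\, m(\theta S/\lambda)\lesssim\eta+\delta$, and the bound on $\rho(U)$ follows.
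\end{proof}

\subsection{An Approximate Stein Identity}\label{sec:stein}

It remains to bound $\eta$. The following lemma does this when $\theta$ is small.

\begin{lemma}\label{lm:stein}
There is a universal constant $C_1\geq2$ such that, for every $G$ independent of $S$, every $\theta\in(0,1/2]$ and every $\delta>0$ with $\dep(U,V)\leq\delta$,
\begin{align*}
\gamma\leq C_1\Big(\theta^{1/6}+\frac\delta{\sqrt\theta}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Since $\gamma\leq2$, we may assume that $\delta\leq\min\{\eta,10^{-5}\}$, and as before that $G$ has median $0$. By Lemmas \ref{lm:bulk} and \ref{lm:size}, $\rho_G\lesssim\eta$ and $\nu\leq K\eta$ for a universal constant $K\geq1$. Apply \eqref{eq:tails} with $(\lambda,R)=(K\eta,1)$, and again with $(\lambda,R)=(K\eta^{1/3},\eta^{-1/3})$. This gives
\begin{align}\label{eq:moments}
\E\, m(\eta S)\lesssim\eta,\qquad\E\, m(G)^2\leq K\eta^{1/3}\rho_G+\E[m(G);|G|\geq K\eta^{1/3}]\lesssim\eta^{4/3}+\delta .
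\end{align}
Let $\psi\in C^2(\R)$ satisfy
\begin{align}\label{eq:psi}
\max\{\|\psi\|_\infty,\|\psi'\|_\infty,\|\psi''\|_\infty,\|\psi'\|_{L^1}\}\leq1\qquad\text{and}\qquad K_\psi:=\sup_x|x\psi(x)|<\infty .
\end{align}
In \eqref{eq:split} take $f(u)=\tanh(u/(K\eta))$ and $g(v)=\psi(v/\kappa)$, so that $g(V)=\psi(S-G/\kappa)$. By Lemma \ref{lm:cov} (3), $|T_1+T_2|\leq2\delta$. We expand the two terms in turn.

\smallskip
\noindent{\it The term $T_1$}: Subtracting $f(G)$ from $f(U)$ does not change the conditional covariance. Also,
$$|f(\theta S+G)-f(G)|\leq2m(\eta S)\qquad\text{and}\qquad|\psi(S-G/\kappa)-\psi(S)|\leq2m(G).$$
So replacing $g(V)$ by $\psi(S)$ changes $T_1$ by at most $8\,\E\, m(\eta S)\,\rho_G\lesssim\eta^2$. Therefore
$$T_1=\Cov[H(S),\psi(S)]+O(\eta^2),\qquad\text{where }H(x):=\E[f(\theta x+G)-f(G)].$$
Put $a:=H'(0)=(\eta/K)\,\E\tanh'(G/(K\eta))$. Since $\P(|G|\leq K\eta)\geq1/2$, we have $a\asymp\eta$. Moreover, $|H(x)|\leq2m(\eta x)$, and Taylor's theorem together with the Lipschitz bound on $H$ gives
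$$|H(x)-ax|\lesssim\min\{\eta^2x^2,\eta|x|\}=\eta|x|\,m(\eta x).$$
Define $\mu:=\E H(S)/a$. By \eqref{eq:moments}, $|\mu|\lesssim1$ and $\E|(H(S)-aS)\psi(S)|\lesssim K_\psi\eta^2$. Hence
\begin{align}\label{eq:T1}
T_1=a\,\E[(S-\mu)\psi(S)]+O\big((1+K_\psi)\eta^2\big).
\end{align}

\smallskip
\noindent{\it The term $T_2$}: Here $\Gamma(z)=\E\psi(S-z/\kappa)$. Let $\chi(z):=\max\{-1,\min\{z,1\}\}$. Using Taylor's theorem for $|z|\leq1$ and boundedness for $|z|>1$,
$$\Gamma(z)=\Gamma(0)-\kappa^{-1}\chi(z)\,\E\psi'(S)+O(m(z)^2).$$
Both $F$ and $\chi$ are nondecreasing, so $\Cov[F(G),\chi(G)]\geq0$. This covariance is at most $2\rho_G$. We may thus define $\sigma\geq0$ by $a\sigma^2=\kappa^{-1}\Cov[F(G),\chi(G)]$, and $\sigma\lesssim1$. By \eqref{eq:moments},
\begin{align}\label{eq:T2}
T_2=-a\sigma^2\,\E\psi'(S)+O(\eta^{4/3}+\delta).
\end{align}

\smallskip
Combining \eqref{eq:T1} and \eqref{eq:T2} and dividing by $a$ gives
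\begin{align}\label{eq:stein}
\big|\E[(S-\mu)\psi(S)-\sigma^2\psi'(S)]\big|\lesssim(1+K_\psi)\Big(\eta^{1/3}+\frac\delta\eta\Big),
\end{align}
where $\mu$ and $\sigma$ do not depend on $\psi$. Given $h\in\mathcal H$, we now use the semigroup solution of Stein's equation (see \cite{barbour}),
$$\psi(x):=\int_0^1\E h'\big(\mu+s(x-\mu)+\sigma\sqrt{1-s^2}\,N\big)\,\dd s .$$
Differentiating $s\mapsto\E h(\mu+s(x-\mu)+\sigma\sqrt{1-s^2}N)$ and using Gaussian integration by parts shows that
$$(x-\mu)\psi(x)-\sigma^2\psi'(x)=h(x)-\E h(\mu+\sigma N).$$
This remains valid for $\sigma=0$. Differentiation under the integral gives $\|\psi^{(k)}\|_\infty\leq\|h^{(k+1)}\|_\infty$ for $k\leq2$, and $\|\psi'\|_{L^1}\leq\|h''\|_{L^1}$. The last display gives $K_\psi\leq2+\sigma^2+|\mu|\lesssim1$. So $\psi$ satisfies \eqref{eq:psi}, and \eqref{eq:stein} yields $|\E h(S)-\E h(\mu+\sigma N)|\lesssim\eta^{1/3}+\delta/\eta$ for all $h\in\mathcal H$.
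\end{proof}

\subsection{Reduction to Small $\theta$}\label{sec:amplify}

Lemma \ref{lm:stein} says nothing when $\theta$ is of constant order. We handle this case by constructing finer decompositions of $S$.

\begin{lemma}\label{lm:amplify}
For every $k\geq1$ there is a random variable $G_k$, independent of $S$, such that
$$\dep\big(\theta^kS+G_k,\ (1-\theta^k)S-G_k\big)\leq36k\sqrt\delta .$$
\end{lemma}

\begin{proof}
Call $\vartheta\in\R$ {\it $t$-admissible} if, for some $G'$ independent of $S$, the pair $(\vartheta S+G',(1-\vartheta)S-G')$ is within $D$-distance $t$ of a pair of independent variables. Such a pair has dependence at most $3t$. The value $1$ is $0$-admissible, with $G'=0$. By Lemma \ref{lm:wedge}, $\theta$ is $t_0$-admissible, where $t_0:=12\sqrt\delta$. We claim that
$$\vartheta\text{ is }t\text{-admissible}\quad\Longrightarrow\quad\theta^2\vartheta\text{ is }(t+2t_0)\text{-admissible}.$$
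By induction, $\theta^k$ is then $kt_0$-admissible for every $k$, which proves the lemma.

To prove the claim, let $G'$ be the variable associated with $\vartheta$, let $V_1$ have the law of $V$, and take $S,G,G',V_1,U^*,V^*$ mutually independent. Consider the linear map
$$\Lambda(u,v,w,z):=\Big(\theta\big(\vartheta(u+w)+z\big),\ u+v-\theta\big(\vartheta(u+w)+z\big)\Big).$$
The two coordinates of $\Lambda(U,V,V_1,G')$ add up to $S$. The first equals $\theta^2\vartheta S+G''$, where $G''=\theta\vartheta(G+V_1)+\theta G'$ is independent of $S$. So this pair has the required form.

We now use \eqref{eq:contraction} three times. First, replace $(U,V)$ by $(U^*,V^*)$ at a cost of $t_0$, to obtain $\Lambda(U^*,V^*,V_1,G')$. Second, the pair $(U^*,V_1)$ has the law of $(U^*,V^*)$ and is independent of $(V^*,G')$. So we may replace it by $(U,V)$ at a further cost of $t_0$, to obtain
$$\Lambda(U,V^*,V,G')=\Big(\theta(\vartheta S+G'),\ \theta\big((1-\vartheta)S-G'\big)+G+V^*\Big).$$
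Third, $G+V^*$ is independent of $(S,G')$. So at a cost of $t$ we may replace $(\vartheta S+G',(1-\vartheta)S-G')$ by a pair $(U^\circ,V^\circ)$ of independent variables, chosen independently of $G+V^*$. The resulting pair $(\theta U^\circ,\theta V^\circ+G+V^*)$ has independent coordinates, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\delta>0$ satisfy $\dep(U,V)\leq\delta\leq c\gamma^{15}$, with $c$ small enough that $\delta\leq10^{-5}$ and Lemma \ref{lm:negative} applies. It suffices to prove $\rho(U)\lesssim\delta/\gamma$ and then let $\delta\downarrow\dep(U,V)$. For $\theta\leq0$ this follows from Lemma \ref{lm:negative} and $\gamma\leq2$.

Suppose $0<\theta\leq1/2$, and put $\theta_0:=(\gamma/(2C_1))^6$. If $\theta\leq\theta_0$, then Lemma \ref{lm:stein} gives $\eta\leq2C_1\delta/\gamma$. Hence $\rho(U)\lesssim\delta/\gamma$ by Lemma \ref{lm:size}.

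If $\theta>\theta_0$, let $k$ be the least integer with $\theta^k\leq\theta_0$. Then $\theta^k>\theta_0^2$ and $k\leq1+\log_2(1/\theta_0)$. Applying Lemma \ref{lm:stein} to the decomposition in Lemma \ref{lm:amplify} gives
$$\frac\gamma2\leq C_1\frac{36k\sqrt\delta}{\theta_0}.$$
Therefore $\delta\gtrsim\gamma^{14}/\log^2(4/\gamma)\gtrsim\gamma^{15}$. This is impossible when $c$ is small enough, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{thm:stability}}\label{sec:stabilitypf}

For $i\in\mathcal I$, let $\omega_i:=C\delta/\gamma_i$, where $C$ is the constant in Theorem \ref{thm:two}. For $i,i'\in\mathcal I$, we have $\gamma_i\geq(\delta/c)^{1/15}$ and $\delta\leq c\gamma_{i'}^{15}$, so $\omega_i\leq Cc\gamma_{i'}^{14}$. Since $\gamma_{i'}\leq2\rho(S_{i'})\leq2$, we can choose $c$ so small that Theorem \ref{thm:two} applies and
\begin{align}\label{eq:omega}
\omega_i\leq\tfrac1{10}\rho(S_{i'})\qquad\text{for all }i,i'\in\mathcal I .
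\end{align}

\smallskip
\noindent{\it Proof of $(1)$}: Fix $i\in\mathcal I$. For $0\leq k\leq d$, define
$$U_k:=\sum_{j\leq k}(\bm M^{-1})_{ij}Y_j\qquad\text{and}\qquad V_k:=\sum_{j>k}(\bm M^{-1})_{ij}Y_j .$$
Then $U_k+V_k=S_i$, and $\dep(U_k,V_k)\leq\Delta(Y)\leq\delta$. Since $U_k$ is a linear form in the sources, it equals $\theta S_i+G$ for some $\theta\in\R$ and some $G$ independent of $S_i$. By Theorem \ref{thm:two},
$$\min\{\rho(U_k),\rho(V_k)\}\leq\omega_i\qquad\text{for every }k .$$
Now $\rho(U_0)=0$, while $\rho(U_d)=\rho(S_i)>\omega_i$ by \eqref{eq:omega}. Let $\pi(i)$ be the least $k$ with $\rho(U_k)>\omega_i$, and put $\lambda_i:=(\bm M^{-1})_{i\pi(i)}$. Then $\rho(U_{\pi(i)-1})\leq\omega_i$ and $\rho(V_{\pi(i)})\leq\omega_i$. Since $S_i-\lambda_iY_{\pi(i)}=U_{\pi(i)-1}+V_{\pi(i)}$, Lemma \ref{lm:rho} (1) gives
\begin{align}\label{eq:source}
\rho(\lambda_iY_{\pi(i)}-S_i)\leq2\omega_i .
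\end{align}
By \eqref{eq:omega}, this also shows that $\lambda_i\neq0$.

To see that $\pi$ is injective, suppose $\pi(i)=\pi(i')$ for some $i\neq i'$, labelled so that $t:=\lambda_{i'}/\lambda_i$ satisfies $|t|\leq1$. Then
$$tS_i-S_{i'}=(\lambda_{i'}Y_{\pi(i')}-S_{i'})-t(\lambda_iY_{\pi(i)}-S_i).$$
By Lemma \ref{lm:rho} (1) and \eqref{eq:source}, $\rho(S_{i'})\leq\rho(tS_i-S_{i'})\leq2\omega_i+2\omega_{i'}$. This contradicts \eqref{eq:omega}.

\smallskip
\noindent{\it Proof of $(2)$}: Let $a:=\lambda_i\bm M_{\pi(i)}-e_i$. By \eqref{eq:source} and Lemma \ref{lm:rho} (2), $\tau\,m(\|a\|)\lesssim\omega_i$. The claim follows because $\sin\angle(\bm M_{\pi(i)},e_i)\leq m(\|a\|)$.

\smallskip
\noindent{\it Proof of $(3)$}: Let $j=\pi(i)$, and let $w$ be a unit vector orthogonal to $\bm M^{-1}e_j$. Then $\langle w,S\rangle=\langle w,\bm M^{-1}Y\rangle$ is a linear combination of the $Y_l$ with $l\neq j$. Hence $\dep(\langle w,S\rangle,\lambda_iY_j)\leq\delta$.

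Write $\langle w,S\rangle=w_iS_i+G$, where $G$ is independent of $S_i$ and has variance at most $v^2$. Put $f(u):=\tanh((u-\E G)/v)$. By \eqref{eq:source}, there is $z\in\R$ with $\E\, m(\lambda_iY_j-z-S_i)\leq2\omega_i$. Lemma \ref{lm:cov} (3) and \eqref{eq:tanh} then give
$$\big|\Cov[f(w_iS_i+G),\tanh S_i]\big|\leq\big|\Cov[f(\langle w,S\rangle),\tanh(\lambda_iY_j-z)]\big|+8\omega_i\lesssim\delta/\gamma_i .$$
With an independent copy $S_i'$ of $S_i$, the covariance on the left equals
$$\tfrac12\E\big[\big(f(w_iS_i+G)-f(w_iS_i'+G)\big)\big(\tanh S_i-\tanh S_i'\big)\big],$$
and the integrand has constant sign. Restrict to the event that $|G-\E G|\leq2v$ and $0$ lies between $S_i$ and $S_i'$. Given $S_i$, this has probability at least $3/8$. As in Lemma \ref{lm:compare}, the absolute value of the covariance is therefore
$$\gtrsim\E\big[m(w_iS_i/v)\,m(S_i)\big]\geq\frac{|w_i|}v\,\E\, m(S_i)^2\geq\frac{|w_i|\tau^2}v .$$
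Thus $|w_i|\lesssim v\delta/(\gamma_i\tau^2)$. The supremum of $|w_i|$ over all such $w$ is $\sin\angle(\bm M^{-1}e_j,e_i)$, which completes the proof. \hfill$\Box$

\section{Proofs of Theorems \ref{thm:ica} and \ref{thm:minimax}}

\subsection{Proof of Theorem \ref{thm:ica}}\label{sec:icapf}

Wedges in $\R^d$ are intersections of two half-spaces, so they form a class of VC dimension $O(d)$. For a class of VC dimension $k$, the expected maximal deviation between the empirical and true probabilities is at most $C\sqrt{k/n}$ \cite[Theorem 8.3.23]{vershynin}. By the bounded differences inequality, with probability at least $1-\alpha$ this deviation exceeds its mean by at most $\sqrt{\log(1/\alpha)/(2n)}$. The adversary changes each empirical probability by at most $\eps$. Hence, for $C_0$ large, with probability at least $1-\alpha$ the empirical distribution $P_n$ of the observed points satisfies
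$$\sup_{E\text{ a wedge}}|P_n(E)-\P(X\in E)|\leq t_n/3 .$$

For every $\bm W$, each of the three probabilities in the definition of $\dep(\langle u,\bm WX\rangle,\langle v,\bm WX\rangle)$ is the probability that $X$ lies in a wedge. On the above event, therefore,
$$|\Delta_n(\bm W)-\Delta(\bm WX)|\leq t_n\qquad\text{for all invertible }\bm W .$$
Since $\Delta(\bm A^{-1}X)=0$, we have $\Delta_n(\hat{\bm W})\leq\Delta_n(\bm A^{-1})\leq t_n$. Finally, every $\bm W\in\mathcal C_n$ satisfies $\Delta(\bm W\bm AS)=\Delta(\bm WX)\leq2t_n$, so Theorem \ref{thm:stability} applies. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:minimax} (2)}\label{sec:lowerpf}

We first construct the source distribution. Let $\varphi$ be the standard normal density. Fix a nonzero even smooth function $h$, supported in $[-1,1]$, with $|h|\leq1$ and $\int h\varphi=0$. For $0<\beta\leq1/2$, let $Z_\beta$ have density $\varphi(1+\beta h)$, and let $q>1$ be the $0.95$ quantile of $N(0,1)$. Then $Z_\beta/q$ is symmetric and $\P(|Z_\beta/q|\leq1)=0.9$. So it is standardized, and $\rho(Z_\beta/q)\geq1/40$ by Proposition \ref{ppn:gamma}.

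\begin{lemma}\label{lm:source}
There is a constant $c_1>0$ such that $\gamma(Z_\beta/q)\geq c_1\beta$ for all $0<\beta\leq1/2$.
\end{lemma}

\begin{proof}
The function $\beta\mapsto\gamma(Z_\beta/q)$ is continuous and positive on $(0,1/2]$. If the lemma fails, there are therefore a sequence $\beta\to0$ and Gaussian laws $N(\mu_\beta,\sigma_\beta^2)$ such that
$$\E g(Z_\beta)-\E g(\mu_\beta+\sigma_\beta N)=o(\beta)$$
for every smooth compactly supported $g$. These laws converge weakly to $N(0,1)$, so $(\mu_\beta,\sigma_\beta)\to(0,1)$. Divide the display by $\beta+|\mu_\beta|+|\sigma_\beta-1|$ and pass to a subsequence. In the limit we obtain a nontrivial linear relation among $h\varphi$, $x\varphi$ and $(x^2-1)\varphi$. This is impossible, because $h$ is nonzero and has compact support.
\end{proof}

Set $\gamma_0:=c_1/2$ and $\beta:=\gamma/c_1$. Let $Z$ have i.i.d.\ coordinates distributed as $Z_\beta$. For an orthogonal matrix $\bm O$, let $P_{\bm O}$ be the law of $\bm OZ$. This is a model in $\mathcal P_{d,\gamma}$, with $\bm A=q\bm O$. We write $\mathsf H$ for the $L^2$ distance between square roots of densities.

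\begin{lemma}\label{lm:hellinger}
For antisymmetric matrices $\bm\Omega$ and $\bm\Omega'$, we have $\mathsf H(P_{\exp\bm\Omega},P_{\exp\bm\Omega'})\lesssim\beta\|\bm\Omega-\bm\Omega'\|_F$.
\end{lemma}

\begin{proof}
Let $\bm O_s:=\exp(\bm\Omega+s(\bm\Omega'-\bm\Omega))$ and $\bm\Xi:=\dot{\bm O}_s^\top\bm O_s$. The matrix $\bm\Xi$ is antisymmetric, and $\|\bm\Xi\|_F\leq\|\bm\Omega-\bm\Omega'\|_F$ by the formula for the derivative of the matrix exponential. The Gaussian factor in the density of $P_{\bm O_s}$ does not depend on $s$. So, with $g:=\log(1+\beta h)$, the score at the point $\bm O_sZ$ is
$$\sum_{k\neq l}\Xi_{kl}\,g'(Z_k)Z_l .$$
Since $g'$ is odd and the $Z_k$ are independent and symmetric, terms that belong to different unordered pairs $\{k,l\}$ are uncorrelated. Also $|g'|\lesssim\beta$. The Fisher information along the path is therefore $\lesssim\beta^2\|\bm\Omega-\bm\Omega'\|_F^2$. The distance $\mathsf H$ is at most half the integral of its square root over $s\in[0,1]$.
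\end{proof}

For $0<t\leq1/10$ and $\xi\in\{0\}\times\{-1,1\}^{d-1}$, define
$$\bm O_\xi:=\exp\Big(\frac{t}{\sqrt{d-1}}\big(\xi e_1^\top-e_1\xi^\top\big)\Big),\qquad\text{so that}\qquad\bm O_\xi e_1=e_1\cos t+\frac{\xi\sin t}{\sqrt{d-1}} .$$
From any matrix $\bm W$ we extract a guess $\hat\xi$ as follows. Take the row that makes the smallest angle with $e_1$, normalize it to a unit vector $w$ with $w_1\geq0$, and let $\hat\xi_k$ be the sign of $w_k$ for $k\geq2$. Ties are broken by a fixed rule. We claim that
\begin{align}\label{eq:decode}
L(\bm W,q\bm O_\xi)\leq t/10\quad\Longrightarrow\quad\hat\xi\text{ has at most }(d-1)/8\text{ wrong signs}.
\end{align}
Indeed, the hypothesis says that $\sin\angle(\bm W_{\pi(k)},\bm O_\xi e_k)\leq t/10$ for some permutation $\pi$ and all $k$. Since $\angle(\bm O_\xi e_k,e_k)\leq t$, the selected row is $\bm W_{\pi(1)}$, and $\|w-\bm O_\xi e_1\|\leq t/5$. Each wrong sign contributes at least $\sin^2t/(d-1)$ to the square of this distance, which proves \eqref{eq:decode}.

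\smallskip
\noindent{\it Sampling error}: We use Assouad's argument (see \cite[Chapter 2]{tsybakov}), with no contamination. Take $t=c\min\{1,\beta^{-1}\sqrt{d/n}\}$. If $\xi$ and $\xi'$ differ in one sign, Lemma \ref{lm:hellinger} shows that the laws of the two samples have total variation distance at most
$$\sqrt n\,\mathsf H(P_{\bm O_\xi},P_{\bm O_{\xi'}})\leq C\sqrt n\,\beta t/\sqrt{d-1}\leq1/2,$$
when $c$ is small. For uniformly random $\xi$, each sign is then guessed wrongly with probability at least $1/4$. So more than $(d-1)/8$ signs are wrong with probability at least $1/8$. By \eqref{eq:decode}, there is a $\xi$ under which $\P(L(\tilde{\bm W},\bm A)>t/10)\geq1/8$.

\smallskip
\noindent{\it Contamination error}: Suppose $\eps>0$, take $t=c\min\{1,\eps/\beta\}$, and fix $\xi$. By Lemma \ref{lm:hellinger}, $P_{\bm O_\xi}$ and $P_{\bm O_{-\xi}}$ are within total variation distance $\eps/4$ when $c$ is small. By Markov's inequality, samples from the two laws can be coupled to differ in at most $\eps n$ points with probability at least $3/4$. Under $P_{\bm O_\xi}$, let the adversary substitute the coupled sample whenever this is permitted. Under $P_{\bm O_{-\xi}}$, let it do nothing. The two laws of the observed data are then within total variation distance $1/4$. By \eqref{eq:decode}, no matrix has loss at most $t/10$ in both models. Hence $\P(L(\tilde{\bm W},\bm A)>t/10)\geq3/8$ in one of them.

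\smallskip
Since $\beta\asymp\gamma$, the larger of the two values of $t$ is $\gtrsim\min\{1,(\sqrt{d/n}+\eps)/\gamma\}$. This completes the proof of Theorem \ref{thm:minimax}. \hfill$\Box$

\end{document}
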